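\documentclass[a4paper,11pt,oneside,final]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[final]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\I}{\mathbf{1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pf}{\mathcal{P}_f}

\title{Property FM for the Thompson groups $T$ and $V$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every amenable action of the Thompson group $T$ or $V$ on a set
has a fixed point. This answers a question of Cornulier, and it extends the
theorem of Haagerup and Olesen that these groups are not inner amenable. More
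strongly, the trivial trace is the only amenable trace on $T$ and on $V$. The
proof rests on a determination of which permutational wreath products with
non-abelian lamps have Kirchberg's factorization property. Using the recent
theorem that $F$ is non-amenable, we also find all amenable traces and all
co-amenable subgroups of~$F$.
\end{abstract}

\maketitle

\section{Introduction}

The Thompson groups $F\subseteq T\subseteq V$ are non-amenable, but they have
the Haagerup property~\cite{Far03}, so no infinite subgroup of them has
property~(T). Haagerup and Olesen~\cite{HO17} proved that $T$ and $V$ are not
inner amenable: the conjugation action on the set of non-trivial elements has
no invariant mean. Their theorem was extended to the Higman--Thompson groups
by Bashwinger and Zaremsky~\cite{BZ22}, and to the R\"over--Nekrashevych groups
by Bashwinger and DeBonis~\cite{BD25}, who also obtained proper proximality
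for a class of groups containing~$V$. Primeness of the group von Neumann
algebras of $T$ and $V$ is proved in~\cite{DDK23}. All these results come from
particular actions or representations. The main result of the present paper,
Theorem~\ref{thm:main}, is that \emph{no} action of $T$ or $V$ on a set without
fixed points has an invariant mean, and that all such actions have a common
spectral gap. Thus $T$ and $V$ have Property~FM, which was introduced by
Glasner and Monod~\cite{GM07}. Whether they do was asked by
Cornulier~\cite[\S1.4]{Cor15}. The result holds for every finitely generated
simple group containing~$T$, for instance for all the Brin--Thompson groups
$nV$. For large $n$, Property~FM of $nV$ also follows from the theorem of Sauer
and Schesler~\cite{SS26} that these groups have property~(T).

We prove a stronger statement about unitary representations. If $G$ is $T$ or
$V$, and $S$ is a finite generating set, then there is a constant $C$ such that
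\begin{equation}\label{eq:main}
 \max_{s\in S}\|(\pi(s)\otimes\I)\xi-\xi\|
 \leq C\max_{s\in S}\|(\pi(s)\otimes\sigma(s))\xi-\xi\|
\end{equation}
for all representations $\pi$ and $\sigma$ of $G$ and all vectors $\xi$ in the
tensor product. This comes from the fact that $G$ has no non-trivial amenable
trace. In particular, $T$ and $V$ do not have the factorization property of
Kirchberg~\cite{Kir94}, although they are sofic by the recent work of
Chaudkhari, Juschenko and Muliarchyk~\cite{CJM26}. The first hyperlinear groups
without the factorization property were found by Thom~\cite{Tho10}, by means
of property~(T). The obstruction used here is of a different kind. We show in
Section~\ref{sec:wreath} that a wreath product $K\wr_X\Gamma$ with $K$
non-abelian has the factorization property exactly when $K$ and $\Gamma$ have
it and the action on $X$ is extensively amenable in the sense
of~\cite{JMMS18}.

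The same theorem applies to $F$, once one knows that $F$ is non-amenable. This
was recently proved by OpenAI~\cite{OAI26}; see also~\cite{KL26,Jus26}. We
deduce in Section~\ref{sec:F} that the amenable traces on $F$ are those which
factor through its abelianization, and that a subgroup of $F$ is co-amenable if
and only if it contains all elements supported in some dyadic interval.
Sections~\ref{sec:wreath} and~\ref{sec:TV} use neither the non-amenability of
$F$ nor the soficity of the Thompson groups.

Let us finally fix the definitions. The group $V$ consists of the right
continuous bijections of $[0,1)$ which are made of finitely many pieces
$t\mapsto 2^nt+q$, with dyadic $q$ and dyadic breakpoints. Those which are
homeomorphisms of $\mathbb R/\mathbb Z$ form the group $T$, and $F$ is the
stabilizer of $0$ in~$T$. We use the following facts from~\cite{CFP96}. The
three groups are finitely generated, and $T$ and $V$ are simple. The commutator
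subgroup $F'$ consists of the elements of $F$ which are the identity near $0$
and $1$; it is simple, and it lies in every non-trivial normal subgroup of~$F$.
For an interval $I$ with distinct dyadic endpoints, the group $F_I$ of elements
of $F$ supported in $I$ is isomorphic to~$F$.

\section{Amenable traces on wreath products}\label{sec:wreath}

All groups are discrete and all representations are unitary. We write
$\|\cdot\|_1$ for the trace norm and for the total variation norm of measures,
and $\|\cdot\|_2$ for the Hilbert--Schmidt norm and the $\ell^2$-norm. A
\emph{trace} on a group $G$ is a positive definite class function $\tau$ with
$\tau(e)=1$. Its \emph{kernel} $\{g:\tau(g)=1\}$ is a normal subgroup.

\begin{definition}
A trace $\tau$ on $G$ is \emph{amenable} if $\tau=\varphi\circ\pi$, where $\pi$
is a representation of $G$ on a Hilbert space $H$ and $\varphi$ is a state on
$B(H)$ invariant under conjugation by $\pi(G)$. The group $G$ has the
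\emph{factorization property} if $\delta_e$ is an amenable trace. We denote by
$N(G)$ the intersection of the kernels of all amenable traces on~$G$.
\end{definition}

These are the usual notions for the full group $C^*$-algebra;
see~\cite[\S\S6.2 and 6.4]{BO08}. Amenable traces pull back along
homomorphisms. Hence
\begin{equation}\label{eq:functor}
 \alpha(N(G_1))\subseteq N(G_2)\quad
 \text{for every homomorphism }\alpha\colon G_1\to G_2,
\end{equation}
and the factorization property passes to subgroups. If $G$ is countable and
$\tau=\varphi\circ\pi$ is amenable, then there are finite rank operators
$\xi_n$ on $H$ with $\|\xi_n\|_2=1$ and
\begin{equation}\label{eq:xi}
 \|\pi(g)\xi_n-\xi_n\pi(g)\|_2\to0,\qquad
 \langle\pi(g)\xi_n,\xi_n\rangle\to\tau(g)\qquad(g\in G).
\end{equation}
This is the standard consequence of Day's convexity argument and the
Powers--St\o rmer inequality; see the proof of~\cite[Theorem~6.2.7]{BO08}.

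An action of a group $\Gamma$ on a set $X$ is \emph{amenable} if $X$ carries an
invariant mean. Let $\Pf(X)$ be the set of finite subsets of $X$. The action is
\emph{extensively amenable} if $\Pf(X)$ carries an invariant mean giving weight
$1$ to $\{E:x\in E\}$, for every $x\in X$. An extensively amenable action on a
non-empty set is amenable~\cite[Lemma~2.1]{JMMS18}. We write
$K\wr_X\Gamma=(\bigoplus_XK)\rtimes\Gamma$, and we let $K_x$ and $k_x$ denote
the copies of $K$ and of $k\in K$ at the point~$x$.

\begin{theorem}\label{thm:wreath}
Let $K$ and $\Gamma$ be countable groups, and let $\Gamma$ act transitively on
a set $X$. If the action is not extensively amenable, then
$[K_x,K_x]\subseteq N(K\wr_X\Gamma)$ for all $x\in X$.
\end{theorem}

The idea is to measure one lamp generator at every site, on both sides of an
operator $\xi_n$ as in~\eqref{eq:xi}. This gives two random configurations.
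They nearly agree at any given site, but they share only finitely much
information, because $\xi_n$ has finite rank. Non-commutativity makes it
impossible to predict a site from the other sites on the same side. The sites
where the second configuration helps to predict the first will then form the
required finite set.

We need two lemmas. For probability measures with $\lambda\leq C\mu$, let
$D(\lambda|\mu)=\int\log(d\lambda/d\mu)\,d\lambda\in[0,\log C]$ be the relative
entropy.

\begin{lemma}\label{lem:entropy}
Let $\lambda\leq C\mu$ be probability measures, and let $(X,\prec)$ be a
countable linearly ordered set. For $x\in X$, let $z_x$ be a measurable
function with $|z_x|\leq1$, and let $\mathcal H_x$ be a sub-$\sigma$-algebra.
Suppose that $\mathcal H_x\vee\sigma(z_x)\subseteq\mathcal H_y$ whenever
$x\prec y$. Then
\[
 \sum_{x\in X}\int\big|\E_\lambda(z_x\mid\mathcal H_x)
 -\E_\mu(z_x\mid\mathcal H_x)\big|^2\,d\lambda\leq2D(\lambda|\mu).
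\]
\end{lemma}

\begin{proof}
Let $D_{\mathcal H}$ be the relative entropy of the restrictions of $\lambda$
and $\mu$ to $\mathcal H$. It is non-negative and increasing in $\mathcal H$.
Let $p_x$ and $q_x$ be the conditional distributions of $z_x$ given
$\mathcal H_x$, under $\lambda$ and $\mu$ respectively. The chain rule and
Pinsker's inequality give
\[
 D_{\mathcal H_x\vee\sigma(z_x)}-D_{\mathcal H_x}
 =\int D(p_x|q_x)\,d\lambda\geq\frac12\int\|p_x-q_x\|_1^2\,d\lambda.
\]
The means of $p_x$ and $q_x$ differ by at most $\|p_x-q_x\|_1$. Moreover, by
monotonicity, the sum of the left hand sides over any finite chain
$x_1\prec\dots\prec x_n$ is at most $D(\lambda|\mu)$.
\end{proof}

For $X$ countable and $f\in\ell^2(X)$, let $\Pi_f$ be the law of the random set
which contains each $x$ independently with probability $1-e^{-|f(x)|^2}$. By
the Borel--Cantelli lemma it is a probability measure on $\Pf(X)$.

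\begin{lemma}\label{lem:poisson}
For $f,f'\in\ell^2(X)$ we have $\|\Pi_f-\Pi_{f'}\|_1\leq2\|f-f'\|_2$.
\end{lemma}

\begin{proof}
Let $p$ be the product of the Poisson distributions with means $|f(x)|^2$, and
define $p'$ in the same way from $f'$. These measures live on the countable set
of finitely supported functions $X\to\mathbb N$, and taking supports maps them
to $\Pi_f$ and $\Pi_{f'}$. A direct computation gives
\[
 \langle\sqrt p,\sqrt{p'}\rangle^2
 =\exp\Big(-\sum_x(|f(x)|-|f'(x)|)^2\Big)\geq1-\|f-f'\|_2^2 .
\]
Now use that $\|p-p'\|_1\leq2(1-\langle\sqrt p,\sqrt{p'}\rangle^2)^{1/2}$, by
the Cauchy--Schwarz inequality.
\end{proof}

Let $\Gamma$ act on a countable set $X$. Put
$\Omega=\mathbb T^X\times\mathbb T^X$, with coordinates $(z_x)$ and $(w_x)$ and
the diagonal shift action. Let $\mathcal M$ be the set of Borel probability
measures $\lambda$ on $\Omega$ such that
$\lambda\leq C\,\lambda^1\otimes\lambda^2$ for some $C$, where $\lambda^1$ and
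$\lambda^2$ are the marginals. Define
\[
 d_x(\lambda)=\inf_h\|z_x-h\|_{L^2(\lambda)},
\]
where $h$ runs through the Borel functions of $(z_y)_{y\neq x}$ with
$|h|\leq1$. The next proof applies the chain rule along an invariant random
order, a device from entropy theory which goes back to Kieffer~\cite{Kie75}.

\begin{proposition}\label{prop:sets}
There is a $\Gamma$-equivariant map $\lambda\mapsto m_\lambda$ from
$\mathcal M$ to the probability measures on $\Pf(X)$ such that, for all
$\lambda,\lambda'\in\mathcal M$ and $x\in X$,
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\|m_\lambda-m_{\lambda'}\|_1\leq10\,\|\lambda-\lambda'\|_1^{1/2}$;
\item $m_\lambda\{E:x\in E\}\geq
 \frac15\max\{0,\,d_x(\lambda)-\|z_x-w_x\|_{L^2(\lambda)}\}^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Give $[0,1]^X$ the product Lebesgue measure. Almost every $t\in[0,1]^X$ defines
a linear order on $X$, by $y\prec x$ if $t_y<t_x$. For such a $t$, put
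\[
 \mathcal F_x=\sigma(z_y:y\prec x),\qquad
 \mathcal G_x=\mathcal F_x\vee\sigma(w_y:y\in X),
\]
and
\[
 f_\lambda(x)=\E_\lambda(z_x\mid\mathcal G_x)-\E_\lambda(z_x\mid\mathcal F_x).
\]
We may choose $f_\lambda(x)$ jointly measurable on $[0,1]^X\times\Omega$, by
martingale convergence along an exhaustion of $X$ by finite sets. Under
$\mu=\lambda^1\otimes\lambda^2$ the families $(z_y)$ and $(w_y)$ are
independent, so
$\E_\mu(z_x\mid\mathcal G_x)=\E_\lambda(z_x\mid\mathcal F_x)$. By
Lemma~\ref{lem:entropy},
\[
 \int\|f_\lambda\|_2^2\,d\lambda\leq2D(\lambda|\mu)<\infty .
\]
Thus $f_\lambda\in\ell^2(X)$ almost surely, and we can define
\[
 m_\lambda=\iint\Pi_{f_\lambda}\,d\lambda\,dt .
\]
As the law of $t$ is $\Gamma$-invariant, $m_{g\lambda}=gm_\lambda$ for all
$g\in\Gamma$.

To prove (i), put $\delta=\|\lambda-\lambda'\|_1$ and
$\theta=\frac12(\lambda+\lambda')$. The marginals of $\lambda$ and $\lambda'$
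are at most twice those of $\theta$, so $\theta\in\mathcal M$. The density
$L=d\lambda/d\theta$ takes values in $[0,2]$, whence
\[
 D(\lambda|\theta)\leq\int(L-1)^2\,d\theta\leq\int|L-1|\,d\theta=\delta/2 .
\]
Apply Lemma~\ref{lem:entropy} to $\lambda\leq2\theta$, once with
$(\mathcal F_x)$ and once with $(\mathcal G_x)$. It gives
$(\int\|f_\lambda-f_\theta\|_2^2\,d\lambda)^{1/2}\leq2\sqrt\delta$ for almost
every $t$. By Lemma~\ref{lem:poisson},
\[
 \|m_\lambda-m_\theta\|_1
 \leq\iint\|\Pi_{f_\lambda}-\Pi_{f_\theta}\|_1\,d\lambda\,dt
 +\|\lambda-\theta\|_1\leq4\sqrt\delta+\delta/2 .
\]
The same bound holds for $\lambda'$. Since $\delta\leq2$, we get~(i).

To prove (ii), observe that $\E_\lambda(z_x\mid\mathcal F_x)$ is one of the
functions $h$ in the definition of $d_x(\lambda)$, and that $w_x$ is
$\mathcal G_x$-measurable. Therefore, with all norms taken in $L^2(\lambda)$,
\begin{align*}
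 \|f_\lambda(x)\|
 &\geq\|z_x-\E_\lambda(z_x\mid\mathcal F_x)\|
 -\|z_x-\E_\lambda(z_x\mid\mathcal G_x)\|\\
 &\geq d_x(\lambda)-\|z_x-w_x\| .
\end{align*}
This implies (ii), because $|f_\lambda(x)|\leq2$ and $1-e^{-r}\geq r/5$ for
$0\leq r\leq4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wreath}]
Let $\tau$ be an amenable trace on $K\wr_X\Gamma$ whose kernel does not contain
some $[K_x,K_x]$. We show that the action is extensively amenable. There are
$k,l\in K$ with
\[
 c=2-2\operatorname{Re}\tau(k_x^{-1}l_x^{-1}k_xl_x)>0,
\]
and $c$ does not depend on $x$, by transitivity. Choose $\pi$ and $(\xi_n)$ as
in~\eqref{eq:xi}, and write $u_x=\pi(k_x)$ and $v_x=\pi(l_x)$. The unitaries
$u_x$ commute, so they have a joint spectral measure $P$ on $\mathbb T^X$. It
satisfies $\pi(g)P(A)\pi(g)^*=P(gA)$ for $g\in\Gamma$.

Left and right multiplication by $P$ are commuting spectral measures on the
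space of Hilbert--Schmidt operators. Together they form a spectral measure on
$\Omega$. Its scalar measure $\lambda_\xi$ at a unit vector $\xi$ satisfies
\[
 \lambda_\xi(A\times B)=\|P(A)\xi P(B)\|_2^2 .
\]
We have $g\lambda_\xi=\lambda_{\pi(g)\xi\pi(g)^*}$ and
$\|\lambda_\xi-\lambda_\eta\|_1\leq2\|\xi-\eta\|_2$, so
\begin{equation}\label{eq:lambda}
\begin{split}
 \|g\lambda_\xi-\lambda_\xi\|_1&\leq2\|\pi(g)\xi-\xi\pi(g)\|_2
 \qquad(g\in\Gamma),\\
 \|z_x-w_x\|_{L^2(\lambda_\xi)}&=\|u_x\xi-\xi u_x\|_2\qquad(x\in X).
\end{split}
\end{equation}

First, we check that $\lambda_\xi\in\mathcal M$ if $\xi$ has finite rank. Write
$\xi=\sum_{i=1}^r s_i\langle\,\cdot\,,b_i\rangle a_i$, with $(a_i)$ and $(b_i)$
orthonormal and $s_1\geq\dots\geq s_r>0$. Then
$\lambda_\xi^1(A)=\sum_i s_i^2\|P(A)a_i\|^2$ and
$\lambda_\xi^2(B)=\sum_i s_i^2\|P(B)b_i\|^2$, and so
\[
 \|P(A)\xi P(B)\|_2\leq\sum_is_i\|P(A)a_i\|\,\|P(B)b_i\|
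 \leq s_r^{-1}\lambda_\xi^1(A)^{1/2}\lambda_\xi^2(B)^{1/2}.
\]
Thus $\lambda_\xi\leq s_r^{-2}\lambda_\xi^1\otimes\lambda_\xi^2$ on rectangles,
and hence on all Borel sets.

Next, we estimate $d_x(\lambda_\xi)$. Let $h$ be a Borel function of
$(z_y)_{y\neq x}$ with $|h|\leq1$, and put $b=\int h\,dP$. This is a
contraction in the von Neumann algebra generated by $\{u_y:y\neq x\}$, so it
commutes with $v_x$. Consequently $u_xv_x-v_xu_x=(u_x-b)v_x-v_x(u_x-b)$, and
\[
 \|(u_xv_x-v_xu_x)\xi\|_2\leq2\|(u_x-b)\xi\|_2+2\|v_x\xi-\xi v_x\|_2 .
\]
Here $\|(u_x-b)\xi\|_2=\|z_x-h\|_{L^2(\lambda_\xi)}$. For $\xi=\xi_n$, the left
hand side tends to $\sqrt c$ and the last term tends to $0$. It follows that
$\liminf_nd_x(\lambda_{\xi_n})\geq\sqrt c/2$.

Last, let $m_n=m_{\lambda_{\xi_n}}$. By~\eqref{eq:xi}, \eqref{eq:lambda} and
Proposition~\ref{prop:sets},
\[
 \|gm_n-m_n\|_1\to0,\qquad\liminf_nm_n\{E:x\in E\}\geq c/20,
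\]
for all $g\in\Gamma$ and $x\in X$. For fixed $j$, the laws of the union of $j$
independent samples of $m_n$ are still asymptotically invariant. A
weak$^*$ cluster point of them is an invariant mean $M_j$ with
$M_j\{E:x\in E\}\geq1-(1-c/20)^j$ for all $x$. Any cluster point of $(M_j)$
shows that the action is extensively amenable.
\end{proof}

Extensive amenability is exactly the right condition. The construction showing
this is a version, for mixed states, of the one that Juschenko and
Monod~\cite{JM13} used for lamplighter actions.

\begin{corollary}\label{cor:wreath}
Let $K$, $\Gamma$ and $X$ be as in Theorem~\ref{thm:wreath}, with $K$
non-abelian. Then $K\wr_X\Gamma$ has the factorization property if and only if
$K$ and $\Gamma$ have it and the action on $X$ is extensively amenable.
\end{corollary}

\begin{proof}
The conditions are necessary, by Theorem~\ref{thm:wreath} and passage to
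subgroups. Conversely, suppose that they hold. By~\eqref{eq:xi}, there are a
representation $\pi$ of $K$ on a space $H$ and asymptotically invariant density
operators $\rho_n$ with $\operatorname{Tr}(\rho_n\pi(k))\to\delta_e(k)$. Choose
such operators $\rho_n'$ for $\Gamma$ as well. By Day's argument there are
asymptotically invariant probability measures $m_n$ on $\Pf(X)$ with
$m_n\{E:x\in E\}\to1$ for all $x$.

Fix a unit vector $v\in H$. The wreath product acts on the infinite tensor
product $\bigotimes_X(H,v)$. Let $\rho_{n,E}$ be the tensor product of $\rho_n$
at the sites in $E$ and the projection onto $\mathbb Cv$ at the other sites.
The density operators $\sum_Em_n(E)\rho_{n,E}\otimes\rho_n'$ are
asymptotically invariant under $\Gamma$ and under each $K_x$, where the wreath
product acts on the last factor through $\Gamma$. The associated positive
definite functions converge to $\delta_e$, which is therefore amenable.
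\end{proof}

For example, $S_3\wr\mathbb F_2$ does not have the factorization property. The
assumption on $K$ cannot be dropped, as $\mathbb Z_2\wr\mathbb F_2$ is
residually finite and so has it.

\section{Property FM for \texorpdfstring{$T$}{T} and
\texorpdfstring{$V$}{V}}\label{sec:TV}

A group has \emph{Property FM} if each of its amenable actions has a finite
orbit. It is \emph{inner amenable} if its conjugation action on the set of
non-trivial elements is amenable. We first explain how the subgroup $N(G)$
controls invariant means and tensor products.

\begin{proposition}\label{prop:control}
Let $G$ be a group, and put $N=N(G)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $g\in N$ and $m$ is an invariant mean on a $G$-set $Y$, then
$m\{y:gy=y\}=1$.
\item If $g\in[N,N]$, then there are a finite set $S\subseteq G$ and a constant
$C$ such that
\[
 \|(\pi(g)\otimes\I)\xi-\xi\|
 \leq C\max_{s\in S}\|(\pi(s)\otimes\sigma(s))\xi-\xi\|
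\]
for all representations $\pi,\sigma$ of $G$ and all vectors $\xi$.
\end{enumerate}
\end{proposition}

\begin{proof}
The state $A\mapsto m(y\mapsto\langle A\delta_y,\delta_y\rangle)$ on
$B(\ell^2(Y))$ is invariant under conjugation by $G$. So
$g\mapsto m\{y:gy=y\}$ is an amenable trace, which proves~(i).

For (ii), write $t_S(\xi)$ for the maximum on the right hand side. Let first
$g\in N$. We claim that there are a finite set $S$ and a $\delta>0$ such that,
for all $\pi$, $\sigma$ and unit vectors $\xi$,
\begin{equation}\label{eq:half}
 t_S(\xi)\leq\delta\quad\Longrightarrow\quad
 |\langle(\pi(g)\otimes\I)\xi,\xi\rangle|\geq\tfrac12 .
\end{equation}
If not, there is a net of counterexamples $(\pi_i,\sigma_i,\xi_i)$, indexed by
the pairs $(S,\delta)$. Let $H_i$ be the space of $\pi_i$, and let $A_i$ denote
the compression of $A\in B(\bigoplus_jH_j)$ to $H_i$. The states
$A\mapsto\langle(A_i\otimes\I)\xi_i,\xi_i\rangle$ are asymptotically invariant
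under conjugation by $\bigoplus_j\pi_j(G)$. A cluster point yields an amenable
trace $\tau$ with $|\tau(g)|\leq\frac12$, contrary to $g\in N$.

We improve~\eqref{eq:half} by taking tensor powers. Let $\xi$ be any unit
vector, and put $t=t_S(\xi)$ and $a=\langle(\pi(g)\otimes\I)\xi,\xi\rangle$.
Consider the representations $(\pi\otimes\bar\pi)^{\otimes n}$ and
$(\sigma\otimes\bar\sigma)^{\otimes n}$, and the vector
$\eta=(\xi\otimes\bar\xi)^{\otimes n}$. The coefficient of $s\in S$ at $\eta$
is
\[
 |\langle(\pi(s)\otimes\sigma(s))\xi,\xi\rangle|^{2n}\geq1-nt^2,
\]
so $t_S(\eta)^2\leq2nt^2$. Whenever $2nt^2\leq\delta^2$, we therefore have
$|a|^{2n}\geq\frac12$, and hence $1-|a|^2\leq1/n$. It follows that
\[
 1-|a|^2\leq4t^2/\delta^2 .
\]
Indeed, take $n=\lfloor\delta^2/2t^2\rfloor$ if $0<2t^2\leq\delta^2$, and let
$n\to\infty$ if $t=0$; in the remaining case there is nothing to prove. Thus
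$\|(\pi(g)\otimes\I)\xi-\zeta\xi\|\leq3t/\delta$ for some $\zeta\in\mathbb T$.

For $g,h\in N$ we can choose a common pair $(S,\delta)$. The scalars cancel in
a commutator, and we get
$\|(\pi(g^{-1}h^{-1}gh)\otimes\I)\xi-\xi\|\leq12t/\delta$. The triangle
inequality extends this to products of commutators.
\end{proof}

An action on a topological space $Z$ is \emph{extremely proximal} if every
proper closed subset can be moved into every non-empty open subset.

\begin{proposition}\label{prop:proximal}
Let $G$ be an extremely proximal group of homeomorphisms of an infinite
Hausdorff space $Z$. If some non-trivial element of $G$ fixes a non-empty open
set pointwise, then $N(G)\neq\{e\}$.
\end{proposition}

\begin{proof}
For a non-empty open set $U$, let $G_U$ be the group of elements fixing
$Z\setminus U$ pointwise. By extreme proximality, $G_U$ contains a conjugate of
the given element, so it is non-trivial. It is also non-abelian. To see this,
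take $a\in G_U\setminus\{e\}$, a non-empty open set $U'\subseteq U$ with
$aU'\cap U'=\emptyset$, and $b\in G_{U'}\setminus\{e\}$; then $aba^{-1}\neq b$.

Choose five disjoint non-empty open sets $U$, $U_1^\pm$, $U_2^\pm$, and
elements $g_1,g_2$ with $g_i(Z\setminus U_i^-)\subseteq U_i^+$. By the
ping-pong argument, every non-empty reduced word in $g_1,g_2$ maps $U$ into one
of the other four sets. So $\Gamma=\langle g_1,g_2\rangle$ is free of rank two,
and the sets $\gamma U$, $\gamma\in\Gamma$, are disjoint. Let $K$ be a
countable non-abelian subgroup of $G_U$. The groups $\gamma K\gamma^{-1}$
commute with each other, so $k_\gamma\mapsto\gamma k\gamma^{-1}$ and the
inclusion of $\Gamma$ define a homomorphism $K\wr_\Gamma\Gamma\to G$. The
translation action of $\Gamma$ on itself is not amenable, and hence not
extensively amenable. Theorem~\ref{thm:wreath} and~\eqref{eq:functor} give
$[K,K]\subseteq N(G)$.
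\end{proof}

\begin{theorem}\label{thm:main}
We have $N(T)=T$ and $N(V)=V$. Let $G$ be $T$ or $V$, or any other finitely
generated group with $N(G)=G$, and let $S$ be a finite generating set. Then the
following hold.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The constant function $1$ is the only amenable trace on $G$.
\item Every invariant mean on a $G$-set is concentrated on the points fixed by
$G$. In particular, $G$ has Property FM.
\item There is a constant $C$ such that~\eqref{eq:main} holds for all
representations $\pi,\sigma$ of $G$ and all vectors $\xi$.
\item There is a $\kappa>0$ such that
$\max_{s\in S}\|sf-f\|_2\geq\kappa\|f\|_2$ for every $G$-set $Y$ without fixed
points and every $f\in\ell^2(Y)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The action of $T$ on the circle is extremely proximal, since $T$ is transitive
on the proper closed arcs with distinct dyadic endpoints. The elements of
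$F_{[0,1/2]}$ fix an open arc pointwise. By Proposition~\ref{prop:proximal},
the normal subgroup $N(T)$ is non-trivial, so it equals $T$. Then $N(V)$
contains $T$, by~\eqref{eq:functor}, so it equals $V$.

Statement (1) says that $N(G)=G$. Statement (2) follows from
Proposition~\ref{prop:control}(i), applied to the elements of $S$.
One-dimensional representations are amenable traces, so (1) shows that $G$ is
perfect. Thus Proposition~\ref{prop:control}(ii) applies to each element of
$S$. Writing the elements of the resulting finite sets as words in $S$, we
obtain~(3).

For (4), let $\pi=\sigma$ be the representation on $\ell^2(Y)$, and put
$\xi=\sum_yf(y)\,\delta_y\otimes\delta_y$. Then
\[
 \|(\pi(s)\otimes\pi(s))\xi-\xi\|=\|sf-f\|_2,\qquad
 \|(\pi(s)\otimes\I)\xi-\xi\|^2=2\sum_{sy\neq y}|f(y)|^2 .
\]
Each point is moved by some $s\in S$. Hence (3) gives
$2\|f\|_2^2\leq|S|\,C^2\max_{s\in S}\|sf-f\|_2^2$.
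\end{proof}

The theorem of Haagerup and Olesen is the case of (2) where the $G$-set is
$G\setminus\{e\}$ with the conjugation action. More generally, a group
containing $T$ is not inner amenable if the centralizer of $T$ in it is
trivial.

By (3), a tensor product $\pi\otimes\sigma$ of representations of $T$ or $V$
has almost invariant vectors only if both factors do. The case where $\sigma$
is trivial shows that~\eqref{eq:main} is sharp up to the value of $C$. Our
proof gives no explicit value for this constant.

\begin{corollary}\label{cor:simple}
Let $G$ be a simple group which contains $T$, or which has an action as in
Proposition~\ref{prop:proximal}. Then $G$ is inner amenable if and only if each
of its finite subsets has non-trivial centralizer. If $G$ is finitely
generated, then it satisfies \textup{(1)--(4)} of Theorem~\ref{thm:main}, and
it is not inner amenable.
\end{corollary}

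\begin{proof}
We have $N(G)=G$. By Proposition~\ref{prop:control}(i), a conjugation invariant
mean gives full weight to the centralizer of each finite set. Conversely, if
each finite set $E$ is centralized by some $g_E\neq e$, then any cluster point
of the net $(\delta_{g_E})$ is an invariant mean on $G\setminus\{e\}$. The last
assertion follows from Theorem~\ref{thm:main}, as $G$ has trivial centre.
\end{proof}

In particular, all the groups $nV$ have Property FM, since they contain $V$ and
are simple~\cite{Bri10} and finitely generated~\cite{HM12}.

\section{Non-amenability of \texorpdfstring{$F$}{F} implies failure of the
factorization property}\label{sec:F}

We now turn to $F$, which has no non-abelian free subgroups. The free group of
the previous section will be replaced by $F$ itself, acting transitively on
$\mathbb D=\mathbb Z[\frac12]\cap(0,1)$. We rely on the following
result~\cite{OAI26}.

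\begin{theorem}[OpenAI]\label{thm:openai}
The group $F$ is not amenable.
\end{theorem}

The next lemma is known; see~\cite[Theorem~1]{Jus26}. We recall how it follows
from Theorem~\ref{thm:openai}. A \emph{standard interval} is one of the form
$[j2^{-n},(j+1)2^{-n}]$ inside $[0,1]$.

\begin{lemma}\label{lem:dyadic}
The action of $F$ on $\mathbb D$ is not extensively amenable.
\end{lemma}

\begin{proof}
Call a finite subset of $\mathbb D$ standard if it cuts $[0,1]$ into standard
intervals. A union of two standard sets is standard, so each
$E\in\Pf(\mathbb D)$ has a largest standard subset $E^\circ$. Let $t_E\in F$
map the intervals cut out by $\{1-2^{-j}:1\leq j\leq|E^\circ|\}$ affinely onto
those cut out by $E^\circ$.

For $g\in F$, choose a standard set $E_g$ whose intervals are mapped affinely
onto standard intervals by $g$. Then $g$ maps the standard sets containing
$E_g$ bijectively onto those containing $gE_g$. For $E\supseteq E_g$ it follows
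that $(gE)^\circ=g(E^\circ)$ and $t_{gE}=gt_E$. Hence $E\mapsto t_E$ would push
a mean witnessing extensive amenability forward to a left invariant mean
on~$F$.
\end{proof}

\begin{theorem}\label{thm:F}
A trace on $F$ is amenable if and only if it factors through $F/F'$. In
particular, $N(F)=F'$, and no group containing $F$ has the factorization
property.
\end{theorem}

\begin{proof}
We use the familiar device of blowing up each point of $\mathbb D$ to an
interval. For a binary word $w=w_1\cdots w_n$, let $I_w$ be the standard
interval with address $w$, and put
$\phi_w=\phi_{w_1}\circ\dots\circ\phi_{w_n}$, where $\phi_0(t)=t/4$ and
$\phi_1(t)=(1+t)/2$. Each $x\in\mathbb D$ is the midpoint of a unique $I_w$.
Define
\[
 J_w=\phi_w([0,1]),\qquad B_x=\phi_w([\tfrac14,\tfrac12]).
\]
These are standard intervals, and $J_w$ is divided into $J_{w0}$, $B_x$ and
$J_{w1}$, in this order. The intervals $B_x$ have disjoint interiors, and their
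union is dense.

By induction, a division of $[0,1]$ into $I_{u_1},\dots,I_{u_n}$, with division
points $x_1<\dots<x_{n-1}$, gives a division into
\[
 J_{u_1},\ B_{x_1},\ J_{u_2},\ \dots,\ B_{x_{n-1}},\ J_{u_n}.
\]
Given $g\in F$, choose the first division so that $g$ maps each $I_{u_i}$
affinely onto some $I_{v_i}$. Let $\hat g\in F$ map $J_{u_i}$ onto $J_{v_i}$
and $B_{x_i}$ onto $B_{gx_i}$, affinely. Since
$\hat g=\phi_{v_i}\phi_{u_i}^{-1}$ on $J_{u_i}$, it maps $B_x$ affinely onto
$B_{gx}$ for every $x\in\mathbb D$. By density, this property determines
$\hat g$, so $g\mapsto\hat g$ is a homomorphism.

Identify $F_{B_x}$ with $F$ through the increasing affine map of $[0,1]$ onto
$B_x$. These subgroups commute with each other, and conjugation by $\hat g$
permutes them in a way compatible with the identifications. We have obtained a
homomorphism $F\wr_{\mathbb D}F\to F$ which is injective on each lamp group. By
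Lemma~\ref{lem:dyadic}, Theorem~\ref{thm:wreath} and~\eqref{eq:functor}, the
normal subgroup $N(F)$ is non-trivial, so it contains $F'$. Thus every amenable
trace factors through $F/F'$. The converse holds because all traces on an
abelian group are amenable.
\end{proof}

As $F'$ is perfect, both parts of Proposition~\ref{prop:control} apply to every
$g\in F'$. Furthermore, Corollary~\ref{cor:simple} now holds, with the same
proof, for every simple group containing~$F$.

\begin{remark}
The braided Thompson group $bV$ is finitely generated~\cite{Bri06}, and it
contains a copy of $F$ on which the quotient map $bV\to V$ is injective.
Zaremsky~\cite{Zar18} proved that every proper normal subgroup of $bV$ lies in
the kernel of this map. Hence $N(bV)=bV$, and Theorem~\ref{thm:main} applies.
In particular, every conjugation invariant mean on $bV$ is concentrated on the
centre. The question of inner amenability of braided Thompson groups was raised
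in~\cite{BZ22}.
\end{remark}

\begin{remark}
A hyperlinear group whose full $C^*$-algebra has the local lifting property has
the factorization property; see~\cite{Oza04,Tho10}. The Thompson groups are
hyperlinear by~\cite{CJM26}, so none of $C^*(F)$, $C^*(T)$ and $C^*(V)$ has the
local lifting property. For $V$, which contains
$\mathbb F_2\times\mathbb F_2$, this also follows from the results of
Ioana~\cite{Ioa26} and Roydor~\cite{Roy26}.
\end{remark}

A subgroup $H$ of a group $G$ is \emph{co-amenable} if the action on $G/H$ is
amenable. By Theorem~\ref{thm:main}, $T$ and $V$ have no proper co-amenable
subgroups. We conclude with the corresponding classification for $F$. The last
step of the proof is an argument of Monod and Popa~\cite{MP03}.

\begin{proposition}
For a subgroup $H$ of $F$, the following are equivalent:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $H$ is co-amenable in $F$.
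\item Every finite subset of $F'$ is contained in a conjugate of $H$.
\item $H$ contains $F_I$ for some interval $I$ with distinct dyadic endpoints.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume (1). By Theorem~\ref{thm:F} and Proposition~\ref{prop:control}(i), each
finite subset of $F'$ fixes a point of $F/H$. This is~(2).

Assume (2). The group $F_{[1/4,1/2]}$ is a finitely generated subgroup of $F'$,
so $H$ contains a conjugate of it. Such a conjugate is of the form $F_I$, which
gives~(3).

Assume (3). After shrinking $I$, we may suppose that $I$ is closed and
contained in $(0,1)$. A finite subset of $F'$ lies in $F_J$ for some closed
dyadic interval $J\subseteq(0,1)$, and $F_J$ is conjugate to $F_I$. So (2)
holds.

Finally, assume (2) again. For each finite subset of $F'$, choose a point of
$F/H$ fixed by it. A cluster point of the corresponding point masses is an
$F'$-invariant mean. The abelian group $F/F'$ acts on the non-empty compact
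convex set of such means, and it has a fixed point by the Markov--Kakutani
theorem. This proves~(1).
\end{proof}

\end{document}
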